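# Poincaré Series of Equivariant Morava K-Theory of Symmetric Products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tamanoi computed the Euler characteristic of the equivariant Morava K-theory of the symmetric products of a $G$-manifold. We compute the even and odd dimensions separately, at every prime and every positive height, with no hypothesis on torsion or on odd classes. The answer is an infinite product whose exponents come from an explicit sequence of quotients of Morava $E$-theory. At odd primes we also determine, naturally and as a Hopf algebra, the Morava K-theory of the extended powers of an arbitrary spectrum. This extends McClure's calculation of mod $p$ K-theory to all heights.

## 1 Introduction and summary of results

Fix a prime $p$ and a height $d\ge1$. Let $j_r$ be the number of subgroups of index $p^r$ in $\mathbb Z_p^d$, with $j_r=0$ for $r<0$, and put $\ell_r=\sum_{i\le r}j_i$. For a finite group $G$, a compact $G$-manifold $M$, and $G_n=G\wr\mathfrak S_n$, Tamanoi [T1, Theorem B] proved
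$$\sum_{n\ge0}q^n\chi\bigl(K(d)^*_{G_n}(M^n)\bigr)=\prod_{r\ge0}(1-q^{p^r})^{-j_r\,\chi(K(d)^*_G(M))}.\tag{1-1}$$
Each coefficient on the left is the difference of two dimensions. We determine both of them. It turns out that they do not depend only on the dimensions of $K(d)^*_G(M)$.

### Poincaré series of symmetric products

Let $E$ be the Morava $E$-theory of the Honda formal group of height $d$ over $\mathbb F_p$. Thus $\mathcal O=\pi_0E=\mathbb Z_p[[u_1,\dots,u_{d-1}]]$, and $[p](x)\equiv x^{p^d}$ modulo the maximal ideal $\mathfrak m$. Let $K=E/(p,u_1,\dots,u_{d-1})$, and grade $K_*$ modulo $2$. The $\mathbb F_p$-dimensions of $K_0$ and $K_1$ of a space are the even and odd dimensions of its $K(d)$-homology, or of its $K(d)$-cohomology, over the coefficient field.

For $i\ge0$ and $dn\ge i$, let $w_{i,n}$ be the coefficient of $x^{p^{dn-i}}$ in the series $[p^n](x)$. Define
$$w_i=\lim_{n\to\infty}w_{i,n}\in\mathcal O,\qquad B_r=E/(w_{r+1},\dots,w_{r+d})\quad(r\ge0).\tag{1-2}$$
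The quotient is the iterated cofiber in $E$-modules. We will see that the limit exists, that $B_0\simeq K$, and that $\pi_0B_r$ is a ring of order $p^{\ell_r}$. When $d=1$ we have $B_r\simeq E/p^{r+1}$.

For a space $X$, put
$$a_r=\log_p|(B_r)_0(X)|,\qquad b_r=\log_p|(B_r)_1(X)|,\qquad a_{-1}=b_{-1}=0.$$
Let $y$ be a variable with $y^2=1$.

**Theorem A.** *Let $p$ be any prime and $d\ge1$. For every space $X$ with $K_*(X)$ finite dimensional,*
$$\sum_{n\ge0}q^n\Bigl(\dim K_0(X^n_{h\mathfrak S_n})+y\dim K_1(X^n_{h\mathfrak S_n})\Bigr)=\prod_{r\ge0}\frac{(1+yq^{p^r})^{\,b_r-b_{r-1}}}{(1-q^{p^r})^{\,a_r-a_{r-1}}}.\tag{1-3}$$
*In particular, for $X=M_{hG}$ this is the generating function of the even and odd dimensions of $K(d)^*_{G_n}(M^n)$.*

We have $a_r-b_r=\ell_r\,\chi(K_*X)$, so setting $y=-1$ recovers (1-1). Here is a case in which the exponents have a closed form.

**Corollary 1-1.** *Suppose that $\pi_*L_{K(d)}(E\wedge X_+)$ is the sum of a free module on $\alpha$ even and $\beta$ odd generators and of suspensions of $E_*/p^{s_1},\dots,E_*/p^{s_t}$, with $s_i\ge1$. Put $\tau_r=\sum_i(j_r-j_{r-s_i})$. Then the series (1-3) equals*
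$$\prod_{r\ge0}\frac{(1+yq^{p^r})^{\beta j_r+\tau_r}}{(1-q^{p^r})^{\alpha j_r+\tau_r}}.$$

For example, let $G=\mathbb Z/p^s$ act freely and linearly on $M=S^3$. The lens space $X$ is parallelizable, so $E\wedge X_+\simeq E\vee\Sigma E/p^s\vee\Sigma^3E$. For every $s\ge1$ the even and odd dimensions of $K(d)^*_G(M)$ are both $2$. The exponents in the product are $2j_r-j_{r-s}$, so the symmetric products detect $s$.

### The Hopf algebra of extended powers

For a spectrum $X$, the sum $\bigoplus_nK_*((X^{\wedge n})_{h\mathfrak S_n})$ is a Hopf algebra graded by the *weight* $n$. Choose $E$-module maps $V:B_r\to B_{r-1}$ that induce the quotient maps on $\pi_0$.

**Theorem B.** *Let $p$ be odd. Up to homotopy there are unique $E$-module maps $F:B_{r-1}\to B_r$ with $FV=p$, and they satisfy $VF=p$. For any spectrum $X$, let $U(X)$ be the even Hopf algebra whose Dieudonné module consists of the groups $(B_r)_0(X)$, in weights $p^r$, with these operators. There is a natural isomorphism of Hopf algebras*
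$$\bigoplus_{n\ge0}K_*\bigl((X^{\wedge n})_{h\mathfrak S_n}\bigr)\cong U(X)\otimes\Lambda\Bigl(\bigoplus_{r\ge0}w_r\cdot(B_r)_1(X)\Bigr),\tag{1-4}$$
*where $w_r\cdot(B_r)_1(X)$ consists of odd primitives of weight $p^r$.*

By the multiplicative Snaith splitting, (1-4) also gives the algebra $K_*(\Omega^\infty\Sigma^\infty X)$ for every connected pointed space $X$. Both theorems record degrees only modulo $2$. At $p=2$ we find the composition factors of the Hopf algebra, but we do not determine the extensions among them.

### Earlier work

The rational analogue of (1-3) is Macdonald's formula [M]. At height one, McClure computed the K-theory of extended powers from the Bockstein spectral sequence [BMMS, Chapter IX]. At higher heights, the known general calculations assume evenness or a flatness condition; see [HKR], [Hu], [K1], [K2], [S1], [R1] and [BF]. In particular, the case $t=0$ of Corollary 1-1 is known. Evenness can fail even when $M$ is a point [Kr]. The extensions of Tamanoi's formulas in [T2] and [GZ] concern generalized Euler characteristics.

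Our method is to show that the Dieudonné module of the Hopf algebra above is a homology theory in $X$. This idea comes from the relation between Brown–Gitler spectra and the ordinary homology of infinite loop spaces, due to Goerss, Lannes and Morel [GLM], [G]. Bousfield [Bo] proved related exactness results for Hopf algebras in K-theory.

The coefficient rings of our homology theories are the quotients of $\mathcal O$ by the Witt filtration of Burklund, Schlank and Yuan [BSY]. Rezk [R2] found generators for this filtration at height two. Geometric descriptions at all heights were given by Taccani [Ta], who also cites independent work of Adepu, Choudhary and Kim. We prove the description that we need, and claim no priority for it.

Section 2 gives generators for the Witt filtration. Section 3 is about Hopf algebras and uses no topology. Theorem A is proved in Section 4 and Theorem B in Section 5.

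## 2 Generators of the Witt filtration

The ring $R_m=E^0(B\mathfrak S_m)/\mathfrak m=K^0(B\mathfrak S_m)$ is finite and local. Its maximal ideal is the kernel of restriction to the trivial group. The power operation $P_m:E^0(X)\to E^0(B\mathfrak S_m\times X)$ is natural and multiplicative, restricts to the $m$-th power on the trivial group, and satisfies
$$P_m(a+b)=\sum_{i+k=m}\operatorname{tr}\bigl(P_i(a)\times P_k(b)\bigr).\tag{2-1}$$
Write $\bar P_m$ for its reduction modulo $\mathfrak m$. The *Witt filtration* consists of the ideals $I_{-1}=\mathcal O$ and
$$I_r=\{a\in\mathcal O\mid \bar P_m(a)=0\text{ for }1\le m\le p^r\}.$$
In [R2] this ideal has index $r+1$. We use two known facts:
$$|\mathcal O/I_r|=p^{\ell_r},\qquad I_r\cap\mathbb Z_p=p^{r+1}\mathbb Z_p.\tag{2-2}$$
The first follows from the cofreeness theorem [BSY, Theorem 3.4 and Proposition 3.27]. The second is part of the theorem on the Witt filtration in the introduction of [R2].

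**Proposition 2-1.** *The limits $w_i$ exist, and $w_0$ is a unit. For $r\ge0$,*
$$I_r=(w_{r+1},\dots,w_{r+d})=(w_{r+1},\dots,w_{r+d-1},\,pw_r).$$
*Both sequences are regular, and multiplication by $p$ induces an injection $\mathcal O/I_{r-1}\to\mathcal O/I_r$.*

*Proof.* The derivative of $[p](x)$ vanishes modulo $\mathfrak m$. Hence $[p]$ turns a congruence of series modulo $\mathfrak m^s$, $s\ge1$, into one modulo $\mathfrak m^{s+1}$. Therefore
$$[p^{n+1}](x)=[p^n]([p](x))\equiv[p^n](x^{p^d})\pmod{\mathfrak m^{n+1}}.$$
So $w_{i,n+1}\equiv w_{i,n}\pmod{\mathfrak m^{n+1}}$, the limits exist, and $w_0\equiv1\pmod{\mathfrak m}$. The elements $w_{1,1},\dots,w_{d,1}$ generate $\mathfrak m$, and hence so do $w_{1,n},\dots,w_{d,n}$.

Fix $n$ and write $f=[p^n](x)=\sum c_kx^k$. Modulo $(c_1,\dots,c_{k-1})$, the fact that $f$ is an endomorphism of the formal group gives
$$c_k\bigl((x_1+x_2)^k-x_1^k-x_2^k\bigr)=0.$$
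It follows that
$$c_k\in(c_1,\dots,c_{k-1})\quad\text{unless $k$ is a power of $p$}.\tag{2-3}$$
For $0\le r<n$, put $\kappa=p^{dn-r}$ and $J_r=(c_k\mid k<\kappa)\subset\mathfrak m$. We show that $J_r=I_r$ when $n$ is large.

*Generators of $J_r$.* Write $f=f_0+f_1$, where $f_0$ consists of the terms of degree less than $\kappa$. Modulo $\mathfrak mJ_r$ and $x^{\kappa+1}$ we have
$$[p](f)\equiv[p](f_1)\equiv pc_\kappa x^\kappa,\qquad f([p](x))\equiv f_0(x^{p^d})+p^\kappa c_\kappa x^\kappa.$$
The two left sides are equal. Thus $c_k\in\mathfrak mJ_r$ for $k<\kappa/p^d$, and $c_{\kappa/p^d}\equiv(p-p^\kappa)c_\kappa\pmod{\mathfrak mJ_r}$. By (2-3) and Nakayama's lemma,
$$J_r=(w_{r+1,n},\dots,w_{r+d,n})=(w_{r+1,n},\dots,w_{r+d-1,n},\,pw_{r,n}).\tag{2-4}$$
In particular $J_0=\mathfrak m$.

*The socle of $\mathcal O/J_r$.* Modulo a prime ideal other than $\mathfrak m$, the formal group has some height $d'<d$. The first nonzero coefficient of $f$ then has degree $p^{d'n}<\kappa$. So $J_r$ is $\mathfrak m$-primary, the sequences (2-4) are regular, and $\mathcal O/J_r$ is Gorenstein.

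For $r\ge1$, let $C=\mathcal O/(w_{r+1,n},\dots,w_{r+d-1,n})$. Then $\mathcal O/J_{r-1}=C/w_{r,n}$ and $\mathcal O/J_r=C/pw_{r,n}$, and $p$ is a nonzerodivisor in $C$. Hence $p:\mathcal O/J_{r-1}\to\mathcal O/J_r$ is injective. By induction, $p^r$ generates the socle of $\mathcal O/J_r$.

*The inclusion $J_r\subset I_r$.* Choose $\nu$ so that the maximal ideal of $R_m$ has zero $\nu$-th power for all $m\le p^r$. Let $k$ be least with $c_k\notin I_r$. By (2-3), $k$ is a power of $p$. Choose $1\le m\le p^r$ with $\bar P_m(c_k)\ne0$, and write $f=\sum_{i<k}c_ix^i+x^kg$. By (2-1),
$$\bar P_m(f)=\bar P_m(x)^k\,\bar P_m(g)\quad\text{in }R_m[[x]],$$
and $\bar P_m(g)$ has the nonzero constant term $\bar P_m(c_k)$.

The class $f$ is the pullback of $x$ along the degree $p^n$ self-map of $\mathbb{CP}^\infty$. By naturality, $\bar P_m(f)$ is obtained from $\bar P_m(x)$ by substituting $x^{p^{dn}}$ for $x$. Since $\bar P_m(x)$ has no constant term, $x^{p^{dn}}$ divides $\bar P_m(f)$.

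On the other hand, $(\bar P_m(x)-x^m)^\nu=0$, so $\bar P_m(x)^k$ divides $x^{m(k+\nu)}$. Thus $x^{p^{dn}}$ divides $x^{m(k+\nu)}\bar P_m(g)$, and $k\ge p^{dn-r}-\nu$. For large $n$, a power of $p$ satisfying this inequality is at least $p^{dn-r}$. Hence $J_r\subset I_r$.

By (2-2), the ideal $I_r/J_r$ does not contain the socle of $\mathcal O/J_r$, so it is zero. Finally, $w_i-w_{i,n}\in\mathfrak mI_r$ for large $n$. Nakayama's lemma allows us to replace $w_{i,n}$ by $w_i$ in (2-4). ∎

## 3 Composition factors of Hopf algebras

For odd $p$, let $\mathcal V$ be the category of $\mathbb Z/2$-graded $\mathbb F_p$-vector spaces with the usual signed symmetry.

For $p=2$, we must allow for the noncommutativity of $K$. Fix constants $\gamma_0,\dots,\gamma_{d-1}\in\mathbb F_2$. Let $\mathcal V$ be the category of $\mathbb Z/2$-graded modules over the exterior algebra on odd operators $Q_0,\dots,Q_{d-1}$. These act as derivations on tensor products, and the symmetry is the flip composed with $\prod_i(1+\gamma_iQ_i\otimes Q_i)$. It is the ordinary flip if the $Q_i$ vanish on one of the two factors.

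Let $\mathcal H$ be the category of commutative and cocommutative Hopf algebras $H=\bigoplus_{n\ge0}H_n$ in $\mathcal V$, graded by weight, with $H_0=\mathbb F_p$ and each $H_n$ finite dimensional. Put
$$\varphi(H)=\sum_nq^n(\dim H_n^{\rm even}+y\dim H_n^{\rm odd}).$$

**Lemma 3-1.** *An object of $\mathcal H$ is free over each of its Hopf subalgebras. The category $\mathcal H$ is abelian, its images are the linear images, and $\varphi$ is multiplicative on short exact sequences.*

*Proof.* We check that the argument of [MM, §4] applies. Let $A\subset H$ be a Hopf subalgebra, and let $\pi:H\to C=\mathbb F_p\otimes_AH$ be the cokernel. A graded linear section of $\pi$ gives an $A$-linear map $A\otimes C\to H$, which is onto by induction on weight.

The map $(1\otimes\pi)\Delta:H\to H\otimes C$ is left $A$-linear. Indeed, the augmentation ideal of $A$ is stable under the $Q_i$, so for $a\in A$ only the term $a\otimes1$ of $\Delta a$ contributes, and on this term the symmetry is the usual one. The composite $A\otimes C\to H\otimes C$ sends $a\otimes c$ to $a\otimes c$ plus terms whose second factor has lower weight. It is therefore injective. Hence $H\cong A\otimes C$ and $\varphi(H)=\varphi(A)\varphi(C)$.

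Weightwise linear duality gives kernels and the corresponding formula for surjections. The category is additive under convolution, with biproduct $\otimes$. If $f$ has linear image $A$, then in
$$\operatorname{coker}(\ker f)\twoheadrightarrow A\hookrightarrow\ker(\operatorname{coker}f)$$
all three objects have the same series $\varphi$. So both maps are isomorphisms. ∎

Let $S_n^+=\mathbb F_p[x]/x^p$ and $S_n^-=\mathbb F_p[x]/x^2$, where $x$ is primitive of weight $n$ and is even or odd respectively. These are simple objects with endomorphism ring $\mathbb F_p$. There are unique integers $e_n(H)$ and $o_n(H)$ with
$$\varphi(H)=\prod_{n\ge1}\Bigl(\frac{1-q^{pn}}{1-q^n}\Bigr)^{e_n(H)}(1+yq^n)^{o_n(H)}.\tag{3-1}$$
They are additive on short exact sequences.

**Lemma 3-2.** *The integers $e_n(H)$ and $o_n(H)$ are nonnegative. For each $n$ there is an exact functor $D_n$ from $\mathcal H$ to finite abelian groups such that $|D_n(H)|=p^{e_n(H)}$.*

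*Proof.* We first show that $H$ is built by finitely many extensions from objects $S_m^\pm$ with $m\le n$ and objects that vanish in weights $1,\dots,n$.

Suppose that the lowest positive weight of $H$ is $m\le n$. Choose a nonzero $x\in H_m$ of pure parity, killed by all the $Q_i$ if $p=2$. It is primitive, so it generates an ordinary monogenic Hopf algebra $A$. This maps onto $S_m^+$ or $S_m^-$, with some kernel $A'$. Both $A'$ and the cokernel of $A\to H$ have smaller total dimension in weights at most $n$ than $H$ does. The claim follows by induction. It shows that $e_n(H)$ and $o_n(H)$ count the factors $S_n^+$ and $S_n^-$.

The category $\operatorname{Ind}(\mathcal H)$ is a Grothendieck abelian category, and $\mathcal H$ embeds in it exactly and fully faithfully [KS, §8.6]. The object $S=S_n^+$ remains simple there. Let $J$ be its injective hull. Then $\operatorname{Hom}(S,J)=\mathbb F_p$.

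If there is a nonzero map $H\to J$, its image contains $S$. Write the preimage of $S$ as a filtered colimit of objects of $\mathcal H$. One of them maps onto $S$, and its image in $H$ exhibits $S$ as a subquotient of $H$ in $\mathcal H$. Thus $\operatorname{Hom}(H,J)=0$ whenever $e_n(H)=0$.

By exactness and the first claim, $|\operatorname{Hom}(H,J)|=p^{e_n(H)}$ for all $H$. Take $D_n(H)$ to be the Pontryagin dual of this group. ∎

## 4 Poincaré series of symmetric products

We now work with $E$-modules. We write $\otimes$ for the smash product over $E$, $N^\vee$ for the dual, and $K_*(N)=\pi_*(K\otimes N)$. A module is *finite* if it has finitely many cells. Since $E_*$ is regular, this is equivalent to $\pi_*N$ being finitely generated. Every cell is equivalent to $E$ or $\Sigma E$.

We recall the following from [S2, §3]. Each quotient $E/u_i$, with $u_0=p$, has an associative unital product for which the Bockstein $Q_i$ is a derivation. For odd $p$ the product can be chosen commutative. In general it differs from its opposite by a multiple of the product composed with $Q_i\otimes Q_i$. Give $K$ the product of these structures. The Künneth isomorphism then makes $K_*$ a symmetric monoidal functor to $\mathcal V$, for suitable $\gamma_i$.

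Put
$$\operatorname{Sym}_nN=(N^{\otimes n})_{h\mathfrak S_n},\qquad \operatorname{Sym}N=\bigoplus_n\operatorname{Sym}_nN,\qquad H(N)=K_*(\operatorname{Sym}N).$$
The functor $\operatorname{Sym}$ takes sums to tensor products. So the fold map and the diagonal of $N$ make $H(N)$ a commutative and cocommutative Hopf algebra in $\mathcal V$, and $H$ is an additive functor. We use the following theorem of Kashiwabara [K1] and Strickland [S1, §5]:

> $H(E)=\bigoplus_nK_*(B\mathfrak S_n)$ is a polynomial algebra on even generators, with $j_r$ generators of weight $p^r$ for each $r\ge0$ and no others.

By Borel's structure theorem [MM, §7], every Hopf subalgebra of $H(E)$ is also polynomial.

A cofiber sequence $N'\to N\to N''$ gives a finite filtration of $\operatorname{Sym}_nN$ with quotients $\operatorname{Sym}_iN'\otimes\operatorname{Sym}_{n-i}N''$. Apply this first to $E\to0\to\Sigma E$, and then induct on cells. We find that $H(N)\in\mathcal H$ for finite $N$, and we obtain (1-1) in the form
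$$\varphi(H(N))\big|_{y=-1}=\prod_r(1-q^{p^r})^{-j_r\chi(N)},\qquad \chi(N)=\dim K_0N-\dim K_1N.\tag{4-1}$$

### Exactness

For finite $N$, put $T_n(N)=D_n(H(N))$.

**Lemma 4-1.** *For a cofiber sequence $E\to Y\to Z$ of finite modules, the sequence $T_n(E)\to T_n(Y)\to T_n(Z)\to0$ is exact. In particular $T_n(\Sigma E)=0$.*

*Proof.* Put $A=H(E)$. Let $A'$, $A''$ and $C$ be the kernel, image and cokernel of $A\to H(Y)$. The $Q_i$ vanish on $A$ because it is even, so $A''$ is central in $H(Y)$.

The equivalence $\operatorname{Sym}Z\simeq\operatorname{Sym}Y\otimes_{\operatorname{Sym}E}E$ gives a multiplicative bar spectral sequence
$$\operatorname{Tor}^A(H(Y),\mathbb F_p)\Longrightarrow H(Z).$$
It converges because it has finitely many nonzero columns in each weight. By Lemma 3-1, $H(Y)$ is free over $A''$ and $A$ is free over $A'$. Change of rings identifies the $E^2$-term with $C\otimes\operatorname{Tor}^{A'}(\mathbb F_p,\mathbb F_p)$.

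Since $A'$ is polynomial, the second factor is exterior on classes of filtration one and odd total degree. Thus $E^2$ is generated in filtrations $0$ and $1$, and the spectral sequence collapses. It follows that $C\to H(Z)$ is injective, and that the series $\varphi$ of its cokernel is a product of factors $1+yq^m$. This cokernel has $e_n=0$. Now apply $D_n$. For the last assertion take $Y=0$. ∎

**Lemma 4-2.** *For finite $N$ there is a natural isomorphism $H(N^\vee)_n\cong\operatorname{Hom}(H(N)_n,\mathbb F_p)$ of $\mathbb Z/2$-graded vector spaces.*

*Proof.* The Tate spectrum $K^{t\mathfrak S_n}$ vanishes [GS]. The Tate construction of $K\otimes(N^\vee)^{\otimes n}$ is a module over it, so it vanishes too. The norm map is therefore a natural equivalence
$$K\otimes\operatorname{Sym}_n(N^\vee)\simeq F_E(N^{\otimes n},K)^{h\mathfrak S_n}=F_E(\operatorname{Sym}_nN,K).$$
The homotopy of the last term is dual to $K_*(\operatorname{Sym}_nN)$. ∎

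**Proposition 4-3.** *The functor $T_n$ takes each cofiber sequence $X\xrightarrow{f}Y\xrightarrow{g}Z$ of finite modules to a sequence that is exact in the middle.*

*Proof.* Exactness is equivalent to
$$e_n(\operatorname{im}H(f))+e_n(\operatorname{im}H(g))=e_n(H(Y)).$$
This condition involves only the ranks of linear maps in each weight and parity. By Lemma 4-2, it holds for a cofiber sequence if and only if it holds for the dual sequence. Lemma 4-1 proves it when $X=E$ and when $Z=\Sigma E$. By duality it also holds when $Z=E$ and when $X=\Sigma E$. Thus it holds whenever $X$ or $Z$ is a single cell.

Now induct on the number of cells of $X$. Let $S\to X$ be the first cell, and put $X'=X/S$ and $Y'=Y/S$. There is a cofiber sequence $X'\to Y'\to Z$.

Suppose that $\alpha\in T_n(Y)$ maps to zero in $T_n(Z)$. By induction, its image in $T_n(Y')$ comes from some $\beta'\in T_n(X')$. The map $X'\to\Sigma S$ factors through $Y'$, and the composite $Y\to Y'\to\Sigma S$ is null. So $\beta'$ maps to zero in $T_n(\Sigma S)$. Exactness for $X\to X'\to\Sigma S$ lifts it to $\beta\in T_n(X)$.

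The element $\alpha-f_*\beta$ maps to zero in $T_n(Y')$. By exactness for $S\to Y\to Y'$, it comes from $T_n(S)$, and hence from $T_n(X)$. ∎

### The representing modules

The scalar maps $a:N\to N$, for $a\in\mathcal O$, make $T_n(N)$ an $\mathcal O$-module.

**Lemma 4-4.** *If $n$ is not a power of $p$, then $T_n=0$. The ideal $I_r$ annihilates $T_{p^r}(N)$ for every finite $N$, and $T_{p^r}(E)\cong\mathcal O/I_r$.*

*Proof.* A polynomial generator of weight $m$ contributes $1$ to each of $e_m,e_{pm},e_{p^2m},\dots$. So $e_{p^r}(H(E))=\ell_r$, and all other $e_n(H(E))$ vanish. The first assertion follows by induction on cells.

The map $\operatorname{Sym}_m(a)$ is multiplication by $P_m(a)\in E^0(B\mathfrak S_m)$. Hence $H(a)$ acts in weight $m$ as multiplication by $\bar P_m(a)\in R_m$. If $a\in I_r$, the image of $H(a)$ vanishes in weights $1,\dots,p^r$. It then has $e_{p^r}=0$, so $T_{p^r}(a)=0$.

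Now let $N=E$ and $a\notin I_r$. Then $\bar P_m(a)\ne0$ for some $1\le m\le p^r$, and cap product with this class is nonzero on $K_*(B\mathfrak S_m)$. The image of $H(a)$ is both a quotient and a Hopf subalgebra of $H(E)$. So it is polynomial on generators whose weights are powers of $p$, and one of these weights is at most $p^r$. Hence it has $e_{p^r}>0$, and $T_{p^r}(a)\ne0$.

We have shown that $T_{p^r}(E)$ is a faithful $\mathcal O/I_r$-module. This ring is Gorenstein by Proposition 2-1, so an element not killed by its socle generates a free submodule. By (2-2), the submodule has the same order as $T_{p^r}(E)$. ∎

**Proposition 4-5.** *Let $z_1,\dots,z_d$ generate $I_r$, and put $B=E/(z_1,\dots,z_d)$. Each generator $\xi$ of $T_{p^r}(E)$ extends to a natural isomorphism*
$$\pi_0(B\otimes N)\cong T_{p^r}(N)$$
*on finite modules. Consequently $B\simeq B_r$, and every element of $I_r$ acts on $B_r$ by a null map.*

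*Proof.* Let $A_i=(E/(z_1,\dots,z_i))^\vee$. There are cofiber sequences $A_i\to A_{i-1}\xrightarrow{z_i}A_{i-1}$. By Proposition 4-3 and Lemma 4-4, each map $T_{p^r}(A_i)\to T_{p^r}(A_{i-1})$ is onto. So $\xi$ lifts to $T_{p^r}(B^\vee)$, and the lift defines a natural transformation
$$\pi_0(B\otimes N)=[B^\vee,N]\longrightarrow T_{p^r}(N).$$
The sequence $z_1,\dots,z_d$ is regular, so $\pi_0B=\mathcal O/I_r$ and $\pi_1B=0$. The transformation is therefore an isomorphism for $N=E$ and $N=\Sigma E$. The five lemma gives the result for all finite $N$. The last assertions follow from Yoneda's lemma and Lemma 4-4. ∎

For a finite module $N$, put $a_r=\log_p|\pi_0(B_r\otimes N)|$ and $b_r=\log_p|\pi_1(B_r\otimes N)|$.

**Theorem 4-6.** *For finite $N$ we have*
$$e_{p^r}(H(N))=a_r,\qquad o_{p^r}(H(N))=b_r-b_{r-1},$$
*and all other $e_n$ and $o_n$ vanish. Hence $\varphi(H(N))$ is the product in (1-3).*

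*Proof.* Lemma 4-4 and Proposition 4-5 give the values of $e_n$. Formula (3-1) becomes
$$\varphi(H(N))=\prod_r(1-q^{p^r})^{-(a_r-a_{r-1})}\prod_n(1+yq^n)^{o_n}.$$
Set $y=-1$ and compare with (4-1). We find that $o_n=0$ unless $n$ is a power of $p$, and that $o_{p^r}=a_r-a_{r-1}-j_r\chi(N)$. Induction on cells gives $a_r-b_r=\ell_r\chi(N)$. Hence $o_{p^r}=b_r-b_{r-1}$. ∎

*Proof of Theorem A.* Since $K_*(X)$ is finite dimensional, $N=L_{K(d)}(E\wedge X_+)$ has finitely generated homotopy [HS, §8]. So $N$ is finite. The map $E\wedge X_+\to N$ is a $K_*$-isomorphism. It therefore induces an isomorphism $\bigoplus_nK_*(X^n_{h\mathfrak S_n})\cong H(N)$. It also becomes an equivalence after tensoring with $B_r$, which lies in the thick subcategory generated by $K$. Now apply Theorem 4-6.

For $X=M_{hG}$, the group $K_*(X)$ is finite dimensional [HKR], and $X^n_{h\mathfrak S_n}=(M^n)_{hG_n}$. ∎

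*Proof of Corollary 1-1.* Choosing generators shows that $N$ is a sum of suspensions of $E$ and of the modules $E/p^{s_i}$. A cell contributes $\ell_r$ to $a_r$ or to $b_r$, according to its parity. By Proposition 2-1, $p^s(\mathcal O/I_r)$ has order $p^{\ell_{r-s}}$. So $E/p^s$ contributes $\ell_r-\ell_{r-s}$ to each of $a_r$ and $b_r$. ∎

## 5 The Hopf algebra structure at odd primes

Let $p$ be odd. We recall the structure theory of connected, weight-graded, commutative and cocommutative Hopf algebras over $\mathbb F_p$, with no finiteness assumption ([MM], [Sc], [Bo], [G]).

Such a Hopf algebra is naturally the tensor product of an even Hopf algebra and the exterior algebra on its odd primitives. The category of even Hopf algebras is equivalent to that of *Dieudonné modules*. These are sequences of abelian groups $D_n$, $n\ge1$, with maps $F:D_n\to D_{pn}$ and $V:D_{pn}\to D_n$, such that $FV=VF=p$, and $pD_n=0$ when $p\nmid n$. In each weight, the cokernel of $F$ is the space of indecomposables and the kernel of $V$ is the space of primitives.

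The functor sending a Hopf algebra to $D_n$ of its even factor preserves filtered colimits and has the properties in Lemma 3-2. We take it as our $D_n$.

**Lemma 5-1.** *Let $A\to A'$ be a map of modules on which every element of $I_r$ acts by a null map. If it is injective, or surjective, on homotopy, then so is $[B_r,A]_*\to[B_r,A']_*$. If $\pi_1A=0$, then $[B_r,A]$ has a filtration by $\mathcal O$-submodules with $2^{d-1}$ quotients, each isomorphic to $\pi_0A$.*

*Proof.* With $C_i=E/(w_{r+1},\dots,w_{r+i})$, there are natural short exact sequences
$$0\to[\Sigma C_{i-1},A]_*\to[C_i,A]_*\to[C_{i-1},A]_*\to0.$$
Induct on $i$. ∎

These sequences also show that the maps $V:B_r\to B_{r-1}$ chosen in Section 1 exist.

*Proof of Theorem B.* We prove the statement for any $E$-module $N$ in place of $E\wedge X$. Both sides of (1-4) preserve filtered colimits, so it suffices to construct a natural isomorphism for finite $N$.

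*The even factor.* On $T_{p^r}(E)\cong\mathcal O/I_r$, the image of $FV=p$ has order $p^{\ell_{r-1}}$. So the Verschiebung $T_{p^r}(E)\to T_{p^{r-1}}(E)$ is onto. Choose generators $\xi_r$ that are compatible with it. By Proposition 4-5 and Yoneda's lemma, the Dieudonné operators are induced by maps $F':B_{r-1}\to B_r$ and $V':B_r\to B_{r-1}$. They satisfy $F'V'=V'F'=p$, and $V'$ induces the quotient map on $\pi_0$.

Starting with $s_0=1$, use Lemma 5-1 to choose $s_r:B_r\to B_r$ with $V's_r=s_{r-1}V$. Each $s_r$ acts on $\pi_0$ by a unit, so it is an equivalence. After changing the isomorphisms of Proposition 4-5 by the $s_r$, we may assume that $V'=V$.

It remains to see that the equation $FV=p$ determines $F$. On homotopy, the dual map $V^\vee:B_{r-1}^\vee\to B_r^\vee$ is obtained by applying $\operatorname{Ext}^d_{\mathcal O}(-,\mathcal O)$ to a surjection of modules of finite length. It is therefore injective. Since $B_r^\vee\simeq\Sigma^{-d}B_r$, Lemma 5-1 shows that $F^\vee\mapsto V^\vee F^\vee$ is injective. This identifies the even factor.

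*The odd factor.* By Theorem 4-6, the odd primitives of $H(N)$ lie in weights $p^r$. Those of weight $p^r$ form a space $O_r(N)$ of dimension $b_r-b_{r-1}$. We have $O_0(N)=K_1(N)$, so assume $r\ge1$ and write $w=w_r$.

The suspension $\sigma:H(N)\to H(\Sigma N)$, in positive weights, kills decomposables and takes values in primitives. We obtain a natural composite
$$\varepsilon:\ T_{p^r}(\Sigma^{-1}N)\xrightarrow{\ \sigma\ }O_r(N)\xrightarrow{\ \sigma\ }\ker V\subset T_{p^r}(\Sigma N).\tag{5-1}$$
By periodicity, its source and target are both $\pi_1(B_r\otimes N)$. So it is induced by a map $\varepsilon:B_r\to B_r$ with $V\varepsilon=0$.

Take $N=\Sigma E$. The bar spectral sequence from $H(E)$ to $H(\Sigma E)$ collapses, as in Lemma 4-1, and $H(\Sigma E)$ is exterior on odd primitives. The one from $H(\Sigma E)$ to $H(\Sigma^2E)$ collapses because its $E^2$-term is even. Thus both suspensions are injective on indecomposables, and the image of $\pi_0\varepsilon$ has order $p^{j_r}$. This is the order of $I_{r-1}/I_r=w(\mathcal O/I_r)$, which contains that image. So the two are equal.

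By Lemma 5-1, the map $V_*:[B_r,B_r]\to[B_r,B_{r-1}]$ is onto, and its target has order $|\mathcal O/I_{r-1}|^{2^{d-1}}$. The same lemma shows that $[B_r,B_r]/w$ has at most this order. Since $w$ annihilates the target, the kernel of $V_*$ is $w[B_r,B_r]$.

Hence $\varepsilon=ws$ for some $s:B_r\to B_r$. By the previous calculation and Nakayama's lemma, $s$ acts on $\pi_0$ by a unit, so it is an equivalence. The image of (5-1) is therefore $w\,\pi_1(B_r\otimes N)$ for every $N$.

To estimate its order, put $L_i=\pi_i\bigl(N/(w_{r+1},\dots,w_{r+d-1})\bigr)$, and write $L_0[a]$ for the kernel of $a$ on $L_0$. Propositions 2-1 and 4-5 give exact sequences
$$0\to L_1/pwL_1\to\pi_1(B_r\otimes N)\to L_0[pw]\to0,$$
$$0\to L_1/wL_1\to\pi_1(B_{r-1}\otimes N)\to L_0[w]\to0.$$
Multiplying the first by $w$, we obtain
$$|w\,\pi_1(B_r\otimes N)|\ \ge\ \frac{|L_1/pwL_1|}{|L_1/wL_1|}\cdot\frac{|L_0[pw]|}{|L_0[w]|}=p^{\,b_r-b_{r-1}}=|O_r(N)|.$$
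But (5-1) factors through $O_r(N)$. So its first map is onto and its second map is injective. This gives the natural isomorphism $O_r(N)\cong w_r\,\pi_1(B_r\otimes N)$, and completes the proof. ∎
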